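# The dipolar Gross–Pitaevskii equation up to and including the ground state threshold: a complete classification

Claude

*Autonomous unpublished manuscript*

**Abstract.** We classify all $H^1$ solutions of the three-dimensional dipolar Gross–Pitaevskii equation whose mass–energy is at most that of the ground states, in the whole unstable regime. Up to symmetries, each ground state gives three exceptional orbits. Every other solution either scatters in both time directions or blows up in finite time in both. We assume no symmetry, no finite variance, and neither uniqueness nor nondegeneracy of ground states. We also extend the scattering criterion of Dinh, Forcella and Hajaiej to the whole unstable regime, and remove the grow-up alternative from their blow-up criterion.

## 1. Introduction

We consider
$$i\partial_tu+\tfrac12\Delta u=(\Gamma|u|^2)u,\qquad \Gamma\rho=\lambda_1\rho+\lambda_2K*\rho,\qquad K(x)=\frac{x_1^2+x_2^2-2x_3^2}{|x|^5}\tag{1.1}$$
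on $\mathbb R^3$. A *solution* is a maximal $H^1$ solution, with lifespan $(T_-,T_+)$. It *scatters forward* if $T_+=\infty$ and $e^{-it\Delta/2}u(t)$ converges in $H^1$ as $t\to\infty$.

By [CMS], $\Gamma$ has symbol $\alpha+\beta\xi_3^2/|\xi|^2$, where $\alpha=\lambda_1-\frac{4\pi}3\lambda_2$ and $\beta=4\pi\lambda_2$. Throughout we assume only the *unstable regime*
$$\min(\alpha,\alpha+\beta)<0.\tag{U}$$
This includes the focusing cubic NLS, $\lambda_2=0>\lambda_1$. The *restricted regime* is
$$\max(\alpha,\alpha+\beta)<0.\tag{R}$$
It forces the potential energy to be negative, and it excludes every repulsive contact interaction $\lambda_1\ge0$.

Set
$$M=\|f\|_2^2,\quad H=\|\nabla f\|_2^2,\quad N=\int(\Gamma|f|^2)|f|^2,\quad E=\tfrac12(H+N),\quad G=H+\tfrac32N=3E-\tfrac12H.$$
A *ground state* is an optimizer $Q$ of the inequality $-N\le CH^{3/2}M^{1/2}$ that solves
$$\mathcal E(Q):=-\tfrac12\Delta Q+Q+(\Gamma|Q|^2)Q=0.$$
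Ground states exist [AS], but their uniqueness and nondegeneracy are not known in general. By the Pohozaev identities they all have the same mass $\mu$, and
$$M(Q)=E(Q)=\mu,\qquad H(Q)=6\mu,\qquad N(Q)=-4\mu$$
(see [DFH, §2.2]). With $y(f)=M(f)H(f)/(6\mu^2)$, the sharp inequality gives
$$-MN\le4\mu^2y^{3/2},\qquad ME\ge\mu^2(3y-2y^{3/2}),\qquad G\ge(1-y^{1/2})H.\tag{1.2}$$

### Previous results

The following is known for the dipolar equation; see also the survey [BF3].

* Let $ME<\mu^2$. Bellazzini and Forcella proved scattering when $y<1$ [BF1]. When $y>1$, finite-time blow-up is known for finite variance, or for cylindrical symmetry with $x_3u_0\in L^2$ [BF2].
* Dinh, Forcella and Hajaiej [DFH] proved, under (R), that $\sup_t(-MN)<4\mu^2$ implies scattering. This extends a cubic NLS result of Duyckaerts and Roudenko [DR2]. Under (U) they proved that $\sup_tG<0$ implies finite-time blow-up *or* unbounded growth in infinite time ("grow-up").
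* At $ME=\mu^2$, [DFH] gives alternatives that include grow-up and convergence to a ground state along a sequence of times, modulo translations. The scattering alternative requires (R).

More is known for the cubic NLS. Duyckaerts and Roudenko [DR1], following Duyckaerts and Merle [DMe], classified threshold solutions using nondegeneracy of the ground state. When $y>1$ they assume radial symmetry or finite variance. Without these assumptions, Gustafson and Inui [GI] obtained blow-up or grow-up. Recently Yang [Y] proved finite-time blow-up for general data with $y>1$ *strictly below* the threshold, and Liu and Yang [LY] extended this to other local powers. For generalized Hartree equations, the threshold classification in [Z] assumes nondegeneracy.

### New results

**Theorem 1 (scattering criterion).** Assume (U). If
$$\limsup_{t\uparrow T_+}\,\bigl(-M(u)N(u(t))\bigr)<4\mu^2,$$
then $u$ scatters forward.

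The standing wave $e^{it}Q$ shows that the constant is sharp. Corollary 3.4 deduces the above-threshold scattering theorem of [DFH] in the whole regime (U).

**Theorem 2 (blow-up criterion).** Assume (U). If $\limsup_{t\uparrow T_+}G(u(t))<0$, then $T_+<\infty$.

By *symmetries* we mean translations in space and time, phase rotations, the scaling $\lambda u(\lambda^2t,\lambda x)$, and time reversal $\bar u(-t)$.

**Theorem 3 (classification).** Assume (U). For each positive ground state $Q$ there are $\kappa>0$ and finite-variance solutions $Q^\pm$ with $M=E=\mu$ and
$$\|Q^\pm(t)-e^{it}Q\|_{H^1}=O(e^{-\kappa t})\qquad(t\to+\infty).$$
The solution $Q^-$ has $y<1$ and scatters backward. The solution $Q^+$ has $y>1$ and blows up backward in finite time.

Let $u$ be any solution with $M(u)E(u)\le\mu^2$ and datum $u_0\in H^1$.

1. If $y(u_0)<1$, then $u$ scatters in both directions, or $u$ is some $Q^-$ up to symmetries.
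2. If $y(u_0)=1$, then $u$ is some $e^{it}Q$ up to symmetries.
3. If $y(u_0)>1$, then $u$ blows up in finite time in both directions, or $u$ is some $Q^+$ up to symmetries.

To my knowledge, part 3 at $ME=\mu^2$ is new even for the cubic NLS.

There are three new ingredients.

* For Theorem 1 we minimize over *finite families* of solutions. This removes the need for a sign of $N$.
* For Theorem 2 we use Yang's multiplier, and we control the nonlocal stress by a Calderón–Zygmund decomposition in one variable (Lemma 4.1).
* For Theorem 3 we replace modulation theory by the inequality $\|\mathcal E(u)\|_{H^{-1}}\le C|H(u)-6\mu|$, which needs no nondegeneracy. It also makes Yang's multiplier effective at the threshold, where the mass–energy gap used in [Y] vanishes.

## 2. Preliminaries

We write $\langle f,g\rangle=\operatorname{Re}\int f\bar g$, $\rho=|u|^2$, $p=\operatorname{Im}(\bar u\nabla u)$ and $P=\int p$. A *$B$-solution* is a solution defined on $[0,\infty)$ with $\|u(t)\|_{H^1}\le B$ there.

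### Standard facts

The operator $\Gamma$ is bounded on $L^r$ for $1<r<\infty$, so the local theory is that of the cubic NLS; see [CMS] and [DFH, §2]. Solutions are unique in $L^\infty_tH^1$, conserve $M,E,P$, and continue as long as $H$ stays bounded. Higher regularity and finite variance persist. Since the nonlinearity is trilinear, the data-to-solution map is smooth in $H^1$ on compact time intervals. We also use three further facts.

**(F1)** The Duhamel operator maps $L^{8/3}_tL^{4/3}_x$ to $L^8_tL^4_x$. Consequently there is $\varepsilon_0>0$ such that a $B$-solution scatters forward if, for some $t_1\ge0$,
$$\|e^{i(t-t_1)\Delta/2}u(t_1)\|_{L^8([t_1,\infty);L^4)}\le\varepsilon_0 .$$
A scattering solution satisfies $\|u(t)\|_4\to0$, and hence $E\ge0$.

**(F2)** Suppose $u_n$ are $B$-solutions and $u_n(0)\rightharpoonup v(0)$ in $H^1$. Then the solution $v$ is a $B$-solution, and $u_n(t)\rightharpoonup v(t)$ for every $t\ge0$. This follows from Arzelà–Ascoli, Rellich's theorem and uniqueness.

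**(F3)** (Profile decomposition [HK].) A bounded sequence $f_n$ in $H^1$ has a subsequence for which there are profiles $\psi^j$ and pairwise divergent translations $x_n^j$ with $f_n(\cdot+x_n^j)\rightharpoonup\psi^j$ and
$$\lim_{J\to\infty}\limsup_{n\to\infty}\Big\|f_n-\sum_{j\le J}\psi^j(\cdot-x_n^j)\Big\|_4=0.$$
These properties imply
$$\sum M(\psi^j)\le\liminf M(f_n),\qquad \sum H(\psi^j)\le\liminf H(f_n),$$
$$\|f_n\|_4^4\to\sum\|\psi^j\|_4^4,\qquad N(f_n)\to\sum N(\psi^j).$$
The last limit uses only that $\Gamma$ is bounded on $L^2$ and commutes with translations.

### The momentum law

Let $\mathcal R_j$ be the multiplier with symbol $\xi_j\xi_3/|\xi|^2$, and let $b_j=\mathcal R_j\rho$. Then $\Gamma\rho=\alpha\rho+\beta b_3$, $\operatorname{curl}b=0$ and $\operatorname{div}b=\partial_3\rho$. It follows that $\rho\,\partial_k\Gamma\rho=\sum_j\partial_j\sigma_{jk}$, with the Maxwell-type stress
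$$\sigma_{jk}=\tfrac\alpha2\rho^2\delta_{jk}+\beta\bigl(\delta_{j3}\,\rho\, b_k-b_jb_k+\tfrac12\delta_{jk}|b|^2\bigr),\qquad|\sigma|\le C(\rho^2+|b|^2).$$
Put $\Pi_{jk}=\operatorname{Re}(\partial_j\bar u\,\partial_ku)+\sigma_{jk}$. Since $\int|b|^2=\int\rho b_3$, we have $\int\operatorname{tr}\Pi=G$.

Solutions satisfy $\partial_t\rho+\operatorname{div}p=0$. For a smooth vector field $X$, bounded together with its derivatives, they also satisfy
$$\frac d{dt}\int X\cdot p=\sum_{j,k}\int\partial_jX_k\,\Pi_{jk}+\frac14\int\nabla\operatorname{div}X\cdot\nabla\rho.\tag{2.1}$$
This is a direct computation for smooth solutions, and it extends to $H^1$ by continuous dependence. For finite variance, $V=\int|x|^2\rho$ and $W=\int x\cdot p$ satisfy $V'=2W$ and $W'=G$.

### An interaction virial

Define the tails
$$\omega_R(f;x_0)=\int_{|x-x_0|>R}\bigl(|f|^2+|\nabla f|^2+|\sigma|\bigr),\qquad\omega_R(f)=\inf_{x_0}\omega_R(f;x_0).$$
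Fix $\varphi\in C_c^\infty$ equal to $|x|^2/2$ on $|x|\le2$, and let $\varphi_R=R^2\varphi(\cdot/R)$. In the spirit of [DM], set
$$I_R=\int\nabla(\varphi_R*\rho)\cdot p,\qquad\text{where }|\nabla(\varphi_R*\rho)|\le CRM.$$
By (2.1) and the continuity equation,
$$I_R'=\sum_{j,k}\iint\partial_j\partial_k\varphi_R(x-\tilde x)\bigl[\rho(\tilde x)\Pi_{jk}(x)-p_j(\tilde x)p_k(x)\bigr]-\frac14\int(\Delta^2\varphi_R*\rho)\rho.$$
The Hessian is bounded, and it is the identity when $x$ and $\tilde x$ lie in a common ball of radius $R$. So for $B$-solutions
$$\bigl|I_R'-MG+|P|^2\bigr|\le C_B\bigl(\omega_R(u(t))+R^{-2}\bigr).\tag{2.2}$$

## 3. The scattering criterion

In this section "scatter" means "scatter forward". The first lemma follows an argument of Tao and Dodson–Murphy [T, DM].

**Lemma 3.1.** There are $\ell,\varepsilon>0$, depending only on $B$, such that every non-scattering $B$-solution satisfies
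$$\int_t^{t+\ell}\|u(s)\|_4^4\,ds\ge\varepsilon\tag{3.1}$$
for all large $t$. In particular $M(u)\ge c(B)>0$.

*Proof.* For $t\ge t_1=t_0+\ell$, write
$$e^{i(t-t_1)\Delta/2}u(t_1)=e^{it\Delta/2}u(0)+A_1+A_2,$$
where $A_1$ and $A_2$ are the Duhamel integrals over $[0,t_0]$ and $[t_0,t_1]$. We estimate each term in $L^8([t_1,\infty);L^4)$.

The first term tends to zero as $t_0\to\infty$. The nonlinearity is bounded in $L^1$, so the dispersive estimate gives $\|A_1(t)\|_\infty\le C_B(t-t_0)^{-1/2}$. Also $\|A_1(t)\|_2\le2B$ by Duhamel's formula. By interpolation, $A_1$ has norm at most $C_B\ell^{-1/8}$. Finally, $A_2$ has norm at most $C\|u\|^3_{L^8([t_0,t_1];L^4)}$.

Choose $\ell$ large and then $\varepsilon$ small. If (3.1) failed at arbitrarily large times $t_0$, (F1) would give scattering. The mass bound follows from $\|u\|_4^4\le CM^{1/2}B^3$. ∎

**Lemma 3.2.** Let $u_n$ be $B$-solutions satisfying (3.1) for all $t\ge0$. Along a subsequence, there are non-scattering $B$-solutions $v^1,\dots,v^k$, with $k\ge1$, such that:

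* (a) $\sum M(v^j)\le\lim M(u_n)$, $\ \sum E(v^j)\le\lim E(u_n)$, and $\sum H(v^j(t))\le\liminf H(u_n(t))$ for each $t\ge0$;
* (b) $\lim_nN(u_n(t))-\sum_jN(v^j(t))\to0$ as $t\to\infty$;
* (c) if $k=1$ and the first two inequalities in (a) are equalities, then $u_n(0)$ converges in $H^1$ after translations.

*Proof.* Apply (F3) to $u_n(0)$, and let $v^j$ be the solution with datum $\psi^j$. By (F2), $v^j$ is a $B$-solution and $u_n(t,\cdot+x_n^j)\rightharpoonup v^j(t)$.

Fix $t$ and put $w_n^J=u_n(t)-\sum_{j\le J}v^j(t,\cdot-x_n^j)$. Then $\limsup_n\|w_n^J\|_{H^1}\le B$. Consider a subsequential weak limit of translates $w_n^J(\cdot+x_n)$.

* If $x_n-x_n^j$ has a bounded subsequence for some $j$, the limit is zero when $j\le J$, and is a translate of $v^j(t)$ when $j>J$.
* Otherwise $u_n(0,\cdot+x_n)\rightharpoonup0$, and the limit is zero by (F2).

So all these limits have mass at most $\sup_{j>J}M(v^j)$, which tends to zero as $J\to\infty$. Lions' inequality
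$$\|w\|_{10/3}^{10/3}\le C\sup_x\|w\|_{L^2(B(x,1))}^{4/3}\|w\|_{H^1}^2$$
and interpolation give $\lim_J\limsup_n\|w_n^J\|_4=0$. Thus the conclusions of (F3) hold at each time $t$, with profiles $v^j(t)$.

The series $\sum\|v^j(t)\|_4^4$ converges uniformly in $t$, because its tail is at most $CB^3\sup_{j>J}M(v^j)^{1/2}$. Hence the total contribution of the scattering profiles to this series, and to $\sum N(v^j(t))$, tends to zero as $t\to\infty$. By (3.1) and dominated convergence, some profile does not scatter. By Lemma 3.1, only finitely many profiles do not scatter.

Keep only these. The discarded profiles have $E\ge0$, so (a) and (b) follow. In (c), equality of masses gives convergence in $L^2$, hence in $L^4$. Equality of energies then gives convergence of $H$. ∎

Call a $B$-solution $v$ *compact* if every sequence $v(t_n)$ with $t_n\ge0$ has a subsequence converging in $H^1$ after translations. In that case $\sup_t\omega_R(v(t))\to0$ as $R\to\infty$.

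**Lemma 3.3.** Let $v\neq0$ be compact, and put $\tilde E=E-|P|^2/(2M)$. Then
$$M\tilde E\ge\mu^2\qquad\text{and}\qquad\frac1T\int_0^T-N(v(t))\,dt\to4\tilde E.$$

*Proof.* The function $\tilde v(t)=e^{-ix\cdot P/M}v(t)$ has energy $\tilde E$, and $G(\tilde v)=G(v)-|P|^2/M$. Average (2.2) over $[0,T]$, let $T\to\infty$, and then let $R\to\infty$. This shows that $G(\tilde v)$ has mean zero. The stated limit follows from $-N=4\tilde E-2G(\tilde v)$.

By continuity, $G(\tilde v(t_n))\to0$ along some sequence. Compactness gives $f$ with $M(f)=M$, $E(f)=\tilde E$ and $G(f)=0$. Then $y(f)\ge1$ by (1.2), and $M\tilde E=MH(f)/6\ge\mu^2$. ∎

**Proof of Theorem 1.** Since $H=2E-N$ is bounded, $u$ is a $B$-solution for some $B$. Suppose it does not scatter, and let $A=\limsup_{t\to\infty}(-N(u(t)))$.

Let $\mathcal C$ be the set of nonempty finite families $(v^1,\dots,v^k)$ of non-scattering $B$-solutions with
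$$\sum M(v^j)\le M(u),\qquad\limsup_{t\to\infty}\Bigl(-\sum N(v^j(t))\Bigr)\le A.$$
It contains $(u)$. The length $k$ is bounded by Lemma 3.1, so $s=\inf_{\mathcal C}\sum(E+M)(v^j)$ is finite. Let $k$ be the largest integer for which there is a minimizing sequence of families of length $k$.

Take such a sequence. Translate the $n$th family in time so that, for all $t\ge0$, its members satisfy (3.1) and $-\sum N\le A+1/n$. Apply Lemma 3.2 to each of the $k$ components and collect all the resulting solutions. By (a) and (b), they form a family in $\mathcal C$ of length at least $k$ with $\sum(E+M)\le s$. It is therefore a minimizer $(v^1,\dots,v^k)$, of length exactly $k$.

Now let $t_n\to\infty$ be arbitrary, and apply Lemma 3.2 to each sequence $v^j(t_n+\cdot)$. Again we obtain a minimizer in $\mathcal C$. By maximality of $k$, each component produces exactly one solution. By minimality of $s$, no mass or energy is lost. By (c), every $v^j$ is compact.

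Averaging in time and using Lemma 3.3, we get
$$A\ge\sum_j4\tilde E(v^j)\ge\sum_j\frac{4\mu^2}{M(v^j)}\ge\frac{4\mu^2}{M(u)}.$$
This contradicts the hypothesis. ∎

**Corollary 3.4.** Assume (U). Let $u_0\ne0$ have finite variance, and suppose that
$$M\Bigl(E-\frac{V'(0)^2}{8V(0)}\Bigr)\le\mu^2,\qquad-MN(u_0)<4\mu^2,\qquad V'(0)\ge0.$$
Then $u$ scatters forward.

*Proof.* As in [DR2], let $z=\sqrt V$. Put $f=e^{-iz'|x|^2/(2z)}u$. Then
$$N(f)=N(u),\qquad E(f)=E-\tfrac12z'^2,\qquad zz''=G(f).$$
The hypotheses give $ME(f(0))\le\mu^2$ and $y(f(0))<1$. As long as $y(f)<1$, (1.2) gives $z''>0$. Since $z'(0)\ge0$, the energy $E(f)$ then strictly decreases. By the second inequality in (1.2), $y(f)$ stays below a constant less than $1$. The first inequality in (1.2) and Theorem 1 finish the proof. ∎

## 4. Finite-time blow-up

### Yang's multiplier

Let $m\ge0$ on $\mathbb R$ satisfy $\sqrt m\in H^1$ and $\int m=M>0$. Put
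$$F(z)=\int_{-\infty}^zm,\qquad m_\triangle(z)=\sup_{r>0,\ \pm}\frac2{r^2}\int_0^r(r-s)\,m(z\pm s)\,ds.$$
The function $m_\triangle\ge m$ is continuous and positive, and it vanishes at infinity. For $\vartheta>0$, let $g_\vartheta$ be the $L^2$ projection of $F/\vartheta$ onto the closed convex set $\{g\in F/\vartheta+L^2:g'\le1\}$.

We quote two one-dimensional facts. They are due to Yang [Y, Lemmas 2.1, 2.2], and are proved at this regularity in [LY, Lemmas 2.1, 2.2].

**(Y1)** The function $g_\vartheta$ is Lipschitz and $0\le g_\vartheta\le M/\vartheta$. Almost everywhere, $g_\vartheta'=1$ on $\{m_\triangle>\vartheta\}$ and $g_\vartheta'=m/\vartheta$ elsewhere.

**(Y2)** We have $m_\triangle\in H^1_{\rm loc}$ and $\int|m_\triangle'|^2/m_\triangle\le C\|(\sqrt m)'\|_2^2$.

Given $\theta>0$ and $L>1$, set $\theta_0=\theta e^{-L}$ and, as in [Y],
$$a=\frac1L\int_{\theta_0}^\theta g_\vartheta\,\frac{d\vartheta}\vartheta,\qquad\mathcal K=\{m_\triangle\le\theta\}.$$
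By (Y1),
$$La'=\log(\zeta/\theta_0)+m(\zeta^{-1}-\theta^{-1}),\qquad \zeta=\min\{\theta,\max\{m_\triangle,\theta_0\}\}.$$
Hence $a''\in L^2$ and $L|a''|\le(|m'|+|m_\triangle'|)/m_\triangle$. Together with (Y2), this gives
$$0\le a\le\frac M{\theta_0},\qquad0\le a'\le1,\qquad a'=1\text{ off }\mathcal K,\qquad\int|a''|^2m\le\frac C{L^2}\|(\sqrt m)'\|_2^2.\tag{4.1}$$
The definition of $m_\triangle$ also gives
$$m(z)\le\theta\quad\text{and}\quad\int_{z-r}^{z+r}m\le4\theta r\qquad(z\in\mathcal K,\ r>0).\tag{4.2}$$

For $0\neq u\in H^1(\mathbb R^3)$ and $k\in\{1,2,3\}$, write $x=(z,x')$ with $z=x_k$. Apply the construction to $m(z)=\int\rho(z,x')\,dx'$. With $e(z)=\int|\nabla u|^2dx'$, we have $|(\sqrt m)'|^2\le e$. Denote the resulting multiplier by $a_k$, and put $S_k=\{x:x_k\in\mathcal K\}$.

### The stress on planes of low density

**Lemma 4.1.** We have $\displaystyle\int_{S_k}|\sigma|\,dx\le C\theta H(u)$, where $C$ depends only on $\lambda_1,\lambda_2$.

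*Proof.* Let $w(z)=\|\rho(z,\cdot)\|_{L^2(\mathbb R^2)}$. The planar Gagliardo–Nirenberg inequality gives $w^2\le Cme$. So $\int_{S_k}\rho^2\le C\theta H$ by (4.2). It remains to prove the same bound for $\mathcal R_j\rho$.

Take a Whitney decomposition of $\mathbb R\setminus\mathcal K$ into intervals $I$, with centres $z_I$ and $|I|\le\operatorname{dist}(I,\mathcal K)\le4|I|$. By (4.2), $\int_Im\le20\theta|I|$. If $w_I$ denotes the mean of $w$ on $I$, Cauchy–Schwarz gives
$$\sum_I|I|\,w_I^2\le C\sum_I\frac1{|I|}\int_Im\int_Ie\le C\theta H.\tag{4.3}$$
Decompose $\rho=\rho_0+\sum_I\rho_I$ in $L^2(\mathbb R^3)$, where
$$\rho_I(z,x')=\mathbf 1_I(z)\Bigl(\rho(z,x')-\frac1{|I|}\int_I\rho(s,x')\,ds\Bigr).$$
By Minkowski's inequality,
$$\|\mathcal R_j\rho_0\|_2^2\le\|\rho_0\|_2^2\le\int_{\mathcal K}w^2+\sum_I|I|w_I^2\le C\theta H.$$

Away from the origin, the kernel $\mathsf k$ of $\mathcal R_j$ satisfies $|\mathsf k|\le C|x|^{-3}$ and $|\nabla\mathsf k|\le C|x|^{-4}$. So for $z\in\mathcal K$ and $s\in I$,
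$$\|\mathsf k(z-s,\cdot)-\mathsf k(z-z_I,\cdot)\|_{L^1(\mathbb R^2)}\le C|I|\,|z-z_I|^{-2}.$$
Since $\rho_I$ has mean zero in its first variable, Young's inequality in $x'$ yields
$$\|\mathcal R_j\rho_I(z,\cdot)\|_{L^2(\mathbb R^2)}\le Cw_I\chi_I(z)\quad(z\in\mathcal K),\qquad\chi_I(z)=\frac{|I|^2}{|I|^2+|z-z_I|^2}.$$

We sum by the classical duality argument for Marcinkiewicz integrals. For $0\le\psi\in L^2(\mathbb R)$ we have $\int\chi_I\psi\le C\int_I\psi^*$, where $\psi^*$ is the Hardy–Littlewood maximal function. Hence
$$\int\psi\sum_Iw_I\chi_I\le C\Bigl(\sum_I|I|w_I^2\Bigr)^{1/2}\|\psi\|_2.$$
By (4.3), $\|\sum_I\mathcal R_j\rho_I\|_{L^2(S_k)}^2\le C\theta H$. ∎

Below, $D^+$ is the upper right Dini derivative. For continuous functions, bounds on $D^+$ can be integrated and compared with ODEs as usual.

**Proposition 4.2.** For a nonzero solution $u$, let $J(t)=\sum_k\int a_k(t,x_k)\,p_k\,dx$. Then $J$ is continuous, and
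$$D^+J\le G+\sum_k\Bigl(\int_{S_k}|\sigma|+\frac CLH^{1/2}\|\nabla u\|_{L^2(S_k)}\Bigr)\le G+C\Bigl(\theta+\frac1L\Bigr)H.\tag{4.4}$$

*Proof.* Fix $k$, and write $a=a_k$ and $q=\int p_k\,dx'$. Since $H^1\subset L^\infty_zL^2_{x'}$, both $q$ and $m'$ are continuous in time with values in $L^1\cap L^2$. The continuity equation gives $F(t)-F(s)=-\int_s^tq$.

Thus the convex sets defining $g_\vartheta$ do not depend on time. Projections onto convex sets are monotone and 1-Lipschitz, so, as observed in [Y],
$$\langle a(t)-a(s),F(t)-F(s)\rangle\ge0,\qquad\|a(t)-a(s)\|_2\le\theta_0^{-1}\|F(t)-F(s)\|_2=O(|t-s|).$$
The increment of $\int aq$ from $s$ to $t$ is
$$\int a(s)\bigl(q(t)-q(s)\bigr)+\int\bigl(a(t)-a(s)\bigr)q(t).$$
This proves continuity. As $t\downarrow s$, we have $q(t)=-\frac{F(t)-F(s)}{t-s}+o_{L^2}(1)$, so the second term is at most $o(t-s)$.

By mollification, (2.1) applies to the fixed field with $k$th component $a(s,x_k)$ and other components zero. So the first term, divided by $t-s$, tends to
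$$\int a'\,\bigl(|\partial_ku|^2+\sigma_{kk}\bigr)\,dx+\frac14\int a''m'\,dz.$$
By (4.1), the first integral is at most $\int\Pi_{kk}+\int_{S_k}|\sigma|$. In the second, $a''=0$ off $\mathcal K$ and $|m'|\le2\sqrt{me}$. So it is at most $CL^{-1}H^{1/2}\|\nabla u\|_{L^2(S_k)}$. Sum over $k$ and apply Lemma 4.1. ∎

**Proof of Theorem 2.** Suppose $T_+=\infty$ and $G\le-\gamma<0$ for large $t$. For these times,
$$H=6E-2G\le(6|E|/\gamma+2)|G|.$$
Choose $\theta$ and $1/L$ so small that (4.4) gives $D^+J\le-|G|/2$. By (4.1), $J^2\le C\theta_0^{-2}M^3H\le C'|G|$. Hence $D^+J\le-c(1+J^2)$, which is impossible on a half-line. ∎

## 5. Estimates on the threshold set

Let $\mathcal T=\{f\in H^1:M(f)=E(f)=\mu\}$. On $\mathcal T$ put $d=H-6\mu$ and $\delta=|d|$. Then
$$G=-d/2,\qquad-N=4\mu+d.$$
The sharp inequality says that on all of $H^1$,
$$\mathcal D:=\Psi(H,M)+N\ge0,\qquad\Psi(H,M)=4\mu\,(H/6\mu)^{3/2}(M/\mu)^{1/2}.$$
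At $(6\mu,\mu)$ we have $\Psi_H=1$ and $\Psi_M=2$. The Fréchet derivatives satisfy $H'+2M'+N'=4\mathcal E$.

**Lemma 5.1.** There are $C,\eta_0>0$ such that the following hold on $\mathcal T$.

* (a) $\|\mathcal E(f)\|_{H^{-1}}\le C\delta(f)$. In particular, $\delta(f)=0$ exactly when $f$ is a ground state.
* (b) If $\phi$ is real and locally Lipschitz with $f\nabla\phi\in L^2$, then
$$\Bigl|\int\nabla\phi\cdot p\Bigr|\le C\min(\delta,\delta^{1/2})\,\|f\nabla\phi\|_2.$$
* (c) If $\delta(f_n)\to0$, then a subsequence converges in $H^1$, after translations, to a ground state.
* (d) If $\delta(f)\le\eta_0$, there is $x_0$ such that $\omega_R(f;x_0)\le C(\delta^2+R^{-3})$ for all $R\ge1$.

*Proof.* (a) Suppose first that $\delta\le\mu$. Then
$$\mathcal D(f)=\Psi(6\mu+d,\mu)-4\mu-d=O(\delta^2).$$
On an $H^1$ ball of fixed radius $r_0$ about $f$, the second derivative $\mathcal D''$ is uniformly bounded. Since $\mathcal D\ge0$, Taylor's formula gives
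$$\|\mathcal D'(f)\|_{H^{-1}}\le\mathcal D(f)/r+Cr\qquad(0<r\le r_0).$$
Take $r=r_0\delta/\mu$, or let $r\to0$ if $\delta=0$. This gives $\|\mathcal D'(f)\|_{H^{-1}}\le C\delta$. The claim follows because $\mathcal D'(f)=4\mathcal E(f)+O_{H^{-1}}(\delta)$.

If $\delta\ge\mu$, we use $L^{6/5}\subset H^{-1}$:
$$\|\mathcal E(f)\|_{H^{-1}}\le C\|f\|_{H^1}+C\|f\|_{18/5}^3\le C(1+H)\le C\delta.$$

(b) This is Banica's argument [Ba]. The inequality $\mathcal D(e^{is\phi}f)\ge0$ gives, for all real $s$,
$$s^2\|f\nabla\phi\|_2^2+2s\int\nabla\phi\cdot p+\Bigl[6\mu+d-6\mu\bigl(1+\tfrac d{4\mu}\bigr)_+^{2/3}\Bigr]\ge0.$$
The bracket is at most $C\min(\delta^2,\delta)$. Take the discriminant.

(c) (Compare [DFH, Lemma 5.1].) By (F3),
$$4\mu=-\sum N(\psi^j)\le\sum\Psi\bigl(H(\psi^j),M(\psi^j)\bigr)\le4\mu\max_j\bigl(M(\psi^j)/\mu\bigr)^{1/2}.$$
So one profile $\psi$ has full mass, and the translated sequence converges to it in $L^2\cap L^4$. Then $\mathcal D(\psi)\ge0$ forces $H(\psi)\ge6\mu$, so the convergence holds in $H^1$.

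(d) By (c), given $\varepsilon>0$ there are $\eta_0$ and $R_0$ with the following property. Whenever $\delta(f)\le\eta_0$, some $x_0$ satisfies $\|\Gamma\rho\|_{L^2(|x-x_0|>R_0)}\le\varepsilon$. Translate so that $x_0=0$, and let $\tau(R)=\|f\|_{H^1(|x|>R)}$.

For $R\ge R_0$, take a cutoff $\chi$ equal to $0$ on $|x|\le R$ and to $1$ on $|x|\ge2R$, with $|\nabla\chi|\le C/R$. Then
$$\langle\mathcal E(f),\chi^2f\rangle=\tfrac12\|\nabla(\chi f)\|_2^2+\|\chi f\|_2^2+\int(\Gamma\rho)|\chi f|^2-\tfrac12\|f\nabla\chi\|_2^2.$$
For a small fixed $\varepsilon$, Sobolev's inequality absorbs the potential term. With (a), we obtain
$$\tau(2R)\le C\delta+CR^{-1}\tau(R).$$
Applying this twice gives $\tau(R)\le C(\delta+R^{-2})$ for $R\ge1$.

Finally, split $\rho$ at $|x|=R$. Use $L^2$ boundedness of $\mathcal R_j$ for the outer part and $|\mathsf k|\le C|x|^{-3}$ for the inner part. This gives
$$\int_{|x|>2R}|\sigma|\le C\tau(R)^4+CR^{-3}.\qquad∎$$

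**Properties of ground states.** Let $Q$ be a ground state. Elliptic regularity gives $Q\in H^s$ for all $s$. By (d), $|x|(|Q|+|\nabla Q|)\in L^2$. Since $|\Delta Q|\le C|Q|$, it follows that $x_jQ\in H^2$.

The function $|Q|$ is also a ground state. It is a nonnegative null vector of
$$L_-=-\tfrac12\Delta+1+\Gamma|Q|^2,$$
whose essential spectrum is $[1,\infty)$. So $0$ is the lowest eigenvalue of $L_-$, and it is simple and isolated. Therefore $|Q|>0$, and $Q$ is a constant phase times $|Q|$.

## 6. Convergence of global threshold solutions

**Proposition 6.1.** Let $u$ be defined on $[0,\infty)$, with $u(0)\in\mathcal T$ and $\delta(u(0))>0$. Suppose that $u$ does not scatter forward. Then $u$ has finite variance and $W(t)\to0$ as $t\to\infty$. Moreover, there are a ground state $Q$ and $c>0$ with
$$\|e^{-it}u(t)-Q\|_{H^1}=O(e^{-ct}).$$

Note that $u$ is not assumed to be bounded in $H^1$.

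*Proof.* If $d$ vanished at some time, $u$ would be a standing wave. So $d$ has a constant sign.

**Step 1: a family of virials.** We claim that for all large $R$ there is a continuous function $J_R$ on $[0,\infty)$ with
$$|J_R|\le C_1R\min(\delta,\delta^{1/2}),\qquad D^+J_R\le-c_1\delta+C_1R^{-3/2},\tag{6.1}$$
where $c_1,C_1>0$ do not depend on $R$ or $t$.

*The case $d>0$.* Let $J_R$ be the functional of Proposition 4.2, with $\theta=\mu/(20R)$ and with $L$ independent of $R$. Its vector field is a gradient of size at most $Ce^LR$. So Lemma 5.1(b) gives the first bound.

Suppose that $\delta\le\eta$, where $\eta\le\eta_0$ is small, and that $R$ is large. By Lemma 5.1(d), the ball $B(x_0,R)$ carries mass at least $\mu/2$. If this ball met $S_k$, then (4.2) with $r=2R$ would give $\mu/2\le8\theta R=2\mu/5$. So every $S_k$ lies outside the ball. The first inequality in (4.4) and Lemma 5.1(d) now give
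$$D^+J_R\le-\tfrac12\delta+C\delta^2+CL^{-1}\delta+CR^{-3/2}.$$
If instead $\delta\ge\eta$, the second inequality in (4.4) gives
$$D^+J_R\le-\tfrac12\delta+C(\theta+L^{-1})(1+6\mu/\eta)\,\delta.$$
In both estimates $C$ is independent of $\eta$, $L$ and $R$. Fix $\eta$ small, then fix $L$ large. Then (6.1) holds for all large $R$.

*The case $d<0$.* Now $u$ is bounded in $H^1$, and we first show that it is compact. Given $t_n\to\infty$, apply Lemma 3.2 to $u(t_n+\cdot)$. The solution $v^1$ satisfies $y(v^1(t))\le M(v^1)/\mu\le1$. It does not scatter, so Theorem 1 and (1.2) force $\limsup_ty(v^1(t))=1$.

Hence $M(v^1)=\mu$, so $k=1$. Also $E(v^1)\ge\mu$ by (1.2). Lemma 3.2(c) shows that $u$ is compact, and Lemma 3.3 then gives $P=0$.

Take $J_R=-I_R$. Lemma 5.1(b) gives the first bound in (6.1). By (2.2),
$$J_R'\le-\tfrac\mu2\delta+C\omega_R(u(t))+CR^{-2}.$$
When $\delta\le\eta$ with $\eta$ small, use Lemma 5.1(d). When $\delta\ge\eta$, use $\sup_t\omega_R(u(t))\to0$. This proves (6.1).

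**Step 2: $\delta$ is integrable.** Put $w=J_R/(C_1R)$ and $\gamma=c_1/C_1$. By (6.1),
$$D^+w\le-\frac\gamma R\max(|w|,w^2)+R^{-5/2}.$$
If $w<-2\gamma^{-1}R^{-3/2}$ at some time, then from that time on $w$ decreases and $D^+w\le-\gamma w^2/(2R)$. This is impossible on a half-line. Using also $D^+w\le-\gamma w/R+R^{-5/2}$, we obtain
$$-2\gamma^{-1}R^{-3/2}\le w(t)\le\delta(0)e^{-\gamma t/R}+\gamma^{-1}R^{-3/2}.$$
Integrating (6.1) over $[T,2T]$ therefore gives
$$\int_T^{2T}\delta\le C\bigl(Re^{-\gamma T/R}+R^{-1/2}+TR^{-3/2}\bigr).$$
With $R=T^{3/4}$, the right side is $O(T^{-1/8})$. Summing over dyadic $T$ shows that
$$\Theta(t):=\int_t^\infty\delta<\infty.$$

**Step 3: convergence.** The function $v=e^{-it}u$ solves $i\partial_tv=\mathcal E(v)$. By Lemma 5.1(a), it has a limit $Q$ in $H^{-1}$, and $h=v-Q$ satisfies $\|h(t)\|_{H^{-1}}\le C\Theta(t)$.

Choose $s_n\to\infty$ with $\delta(s_n)\to0$. By Lemma 5.1(c), along a subsequence $v(s_n,\cdot+x_n)$ converges to a ground state. Then $Q(\cdot+x_n)$ has the same nonzero limit in $H^{-1}$. So $x_n$ is bounded, and $Q$ is a ground state. Moreover,
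$$\|h\|_{H^1}^2=d-2\langle(1-\Delta)Q,h\rangle\le\delta+C\Theta.\tag{6.2}$$

**Step 4: finite variance and exponential rate.** Deducing finite variance from convergence is an idea used in [DR1, GI]. Let $V_r=\int\min(|x|,r)^2\rho$. Lemma 5.1(b) gives $|V_r'|\le C\delta\sqrt{V_r}$, uniformly in $r$. Integrate from $t$ to $s_n$, let $n\to\infty$ using (6.2), and then let $r\to\infty$. We get
$$\sqrt{V(t)}\le\||x|Q\|_2+C\Theta(0).$$
Lemma 5.1(b) now gives $|W|\le C\delta$, so $W(s_n)\to0$. Since $W'=-d/2$ has a constant sign,
$$\Theta(t)=2|W(t)|\le C\delta(t)=-C\Theta'(t).$$
Hence $W\to0$ and $\Theta$ decays exponentially.

Each interval $[t-1,t]$ contains a time $s$ with $\delta(s)\le\Theta(t-1)$. By (6.2), $\|h(s)\|_{H^1}$ is exponentially small. The flow is Lipschitz near $Q$ on time intervals of length one, so $\|h(t)\|_{H^1}$ is exponentially small too. ∎

## 7. Exponentially convergent solutions

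Fix a ground state $Q>0$, and regard $H^1$ as a real space. Put $L_+=L_-+2Q\,\Gamma(Q\,\cdot)$ and
$$\mathcal Lh=\mathcal E'(Q)h=L_+\operatorname{Re}h+iL_-\operatorname{Im}h,\qquad\mathcal B(h,g)=\langle\mathcal Lh,g\rangle.$$
Let $U(t)$ be the group on $H^1$ generated by $-i\mathcal L$. It preserves the symmetric form $\mathcal B$.

The next lemma uses no information about $\ker L_+$. See [LZ] for a general theory of such decompositions.

**Lemma 7.1.** There are $\kappa>0$, a function $Y\in H^2$ with $\langle\nabla Q,\nabla Y\rangle>0$, and a splitting $H^1=\mathbb RY\oplus\mathbb R\bar Y\oplus X_c$ into closed invariant subspaces, such that
$$U(t)Y=e^{-\kappa t}Y,\qquad U(t)\bar Y=e^{\kappa t}\bar Y,\qquad\|U(t)|_{X_c}\|\le C(1+|t|).$$

*Proof.* On the hyperplane $Z=\{h:\langle\nabla Q,\nabla h\rangle=0\}$ we have
$$0\le\mathcal D''(Q)[h,h]=4\mathcal B(h,h)+\Psi_{MM}\,(M'(Q)h)^2.$$
Since $\Psi_{MM}<0$, the form $\mathcal B$ is nonnegative on $Z$.

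Scaling gives $L_+(Q+x\cdot\nabla Q)=-2Q$. Also $\langle L_+Q,Q\rangle=2N(Q)=-8\mu$. So $f_0=\frac32Q+x\cdot\nabla Q$, which is orthogonal to $Q$, satisfies $\langle L_+f_0,f_0\rangle=-3\mu<0$.

We now use the classical variational construction of the real eigenvalue. On real functions orthogonal to $Q$, the operator $L_-$ is invertible and $\langle L_-f,f\rangle\simeq\|f\|_{H^1}^2$. Let $\nu(f)=\langle L_-^{-1}f,f\rangle$. Since $\|f\|_2^4\le\langle L_-f,f\rangle\,\nu(f)$, we have
$$\langle L_+f,f\rangle\ge c\|f\|_{H^1}^2-C\nu(f).$$
The form of $L_+-L_-$ is weakly continuous on $H^1$. Hence $\langle L_+f,f\rangle$ attains a negative minimum $-\kappa^2$ on $\{f\perp Q:\nu(f)\le1\}$. A minimizer satisfies
$$L_+f+\kappa^2L_-^{-1}f\in\mathbb RQ.$$
Put $g=L_+f/\kappa$ and $Y=f+ig$. Then $L_-g=-\kappa f$, so $-i\mathcal LY=-\kappa Y$ and $-i\mathcal L\bar Y=\kappa\bar Y$. Since $\mathcal B(f,f)<0$, we have $f\notin Z$. Choose its sign so that $\langle\nabla Q,\nabla f\rangle>0$.

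We have $\mathcal B(Y,Y)=\mathcal B(\bar Y,\bar Y)=0$ and $\mathcal B(Y,\bar Y)=-2\kappa^2$. So the $\mathcal B$-orthogonal complement $X_c$ of $\{Y,\bar Y\}$ is a closed invariant complement.

The form $\mathcal B$ is nonnegative on $X_c$. Otherwise it would be negative definite on a plane containing $f$, and this plane would meet $Z$ nontrivially.

Let $h\in X_c$ and $\psi\in H^1$, and let $\psi_c$ be the $X_c$ component of $\psi$. Cauchy–Schwarz for $\mathcal B$ on $X_c$ gives
$$|\mathcal B(U(t)h,\psi)|=|\mathcal B(U(t)h,\psi_c)|\le C\,\mathcal B(h,h)^{1/2}\|\psi\|_{H^1}.$$
Thus $\|\partial_tU(t)h\|_{H^{-1}}=\|\mathcal LU(t)h\|_{H^{-1}}\le C\|h\|_{H^1}$. Integrate in time and use the elliptic bound
$$\|\psi\|_{H^1}\le C\bigl(\|\mathcal L\psi\|_{H^{-1}}+\|\psi\|_{H^{-1}}\bigr).\qquad∎$$

**Proposition 7.2.** For each $A\in\mathbb R$ there is a unique solution $u^A$ with
$$e^{-it}u^A(t)=Q+Ae^{-\kappa t}Y+O_{H^1}(e^{-2\kappa t})\qquad(t\to\infty).\tag{7.1}$$
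Every solution with $\|e^{-it}u(t)-Q\|_{H^1}=O(e^{-\gamma t})$ for some $\gamma>0$ is one of the $u^A$.

*Proof.* We use the Lyapunov–Perron method. Put $U=U(1)$ and $h_n=e^{-in}u(n)-Q$. Near $0$, the time-one map has the form
$$h_{n+1}=Uh_n+r(h_n),\qquad r(0)=0,\qquad\|r(h)-r(\tilde h)\|\le C(\|h\|+\|\tilde h\|)\|h-\tilde h\|,$$
with all norms in $H^1$. Consider the equation
$$h_n=Ae^{-\kappa n}Y-\sum_{j\ge n}U^{n-1-j}r(h_j),\qquad n\ge n_0.\tag{7.2}$$
We have $\|U^{-j}\|\le Ce^{\kappa j}$ for $j\ge0$. So for every large $n_0$, the right side is a contraction of the ball $\sup_{n\ge n_0}e^{3\kappa n/4}\|h_n\|\le1$.

The fixed point is an orbit of the time-one map. Equation (7.2) gives first $h_n=O(e^{-\kappa n})$, and then $h_n=Ae^{-\kappa n}Y+O(e^{-2\kappa n})$. Smoothness of the flow on unit time intervals gives (7.1).

Conversely, let $h_n=O(e^{-\gamma n})$ be an orbit. Let $\pi$ be the projection onto $\mathbb RY$ in the splitting of Lemma 7.1. Since $\|U^{-j}(1-\pi)\|\le C(1+j)$, we have
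$$(1-\pi)h_n=-\sum_{j\ge n}U^{n-1-j}(1-\pi)r(h_j)=O(e^{-2\gamma n}),\qquad\pi h_{n+1}=e^{-\kappa}\pi h_n+O(e^{-2\gamma n}).$$
So $\gamma$ can be replaced by any number less than $\min(2\gamma,\kappa)$. After finitely many steps, $\gamma>3\kappa/4$.

Then $e^{\kappa n}\pi h_n$ converges to some $AY$. The sequence $h_n$ solves (7.2) and lies in the ball for large $n_0$. Hence $u=u^A$. This also proves uniqueness. ∎

## 8. Proof of Theorem 3

**The special solutions.** Set $Q^\pm=u^{\pm1}$. By the conservation laws and (7.1), they lie in $\mathcal T$, and
$$H(Q^\pm(t))-6\mu=\pm2e^{-\kappa t}\langle\nabla Q,\nabla Y\rangle+O(e^{-2\kappa t}).$$
So $\pm d>0$ along $Q^\pm$. By uniqueness in Proposition 7.2, $u^0=e^{it}Q$ and $e^{-is}u^A(t+s)=u^{Ae^{-\kappa s}}(t)$. Thus every $u^A$ with $A\ne0$ is $Q^+$ or $Q^-$ up to symmetries.

We use the following observation twice. A solution in $\mathcal T$ with $d<0$ is global, because $H$ is bounded. A solution in $\mathcal T$ with $d>0$ cannot scatter, because $N<-4\mu$.

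By Proposition 6.1, after a time translation, $Q^\pm$ has finite variance and $W(t)\to0$ as $t\to+\infty$. Suppose it were also global and non-scattering backward. Proposition 6.1, applied to the time-reversed solution, would give $W(t)\to0$ as $t\to-\infty$. This is impossible, because $W'=-d/2$ has a strict sign. By the observation, $Q^-$ scatters backward and $Q^+$ blows up backward in finite time.

**The case $ME<\mu^2$.** By (1.2), $y(u(t))$ avoids a neighbourhood of $1$. If $y<1$, then (1.2) and Theorem 1 give scattering in both directions. If $y>1$, then
$$MG=3ME-3\mu^2y\le3(ME-\mu^2)<0,$$
and Theorem 2 gives finite-time blow-up in both directions.

**The case $ME=\mu^2$.** Rescale so that $u_0\in\mathcal T$. If $y=1$, then $u_0$ is a ground state by Lemma 5.1(a), and $u$ is a standing wave.

Let $y\ne1$. If $u$ is global and non-scattering in some time direction, Propositions 6.1 and 7.2 show that $u$ is some $Q^\pm$ up to symmetries, with the sign of $y-1$. Otherwise, in each direction $u$ either scatters or blows up in finite time. By the observation, it scatters in both directions if $y<1$, and it blows up in finite time in both directions if $y>1$. ∎

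## References

[AS] P. Antonelli, C. Sparber, *Existence of solitary waves in dipolar quantum gases*, Physica D 240 (2011).

[Ba] V. Banica, *Remarks on the blow-up for the Schrödinger equation with critical mass on a plane domain*, Ann. Sc. Norm. Super. Pisa (5) 3 (2004).

[BF1] J. Bellazzini, L. Forcella, *Asymptotic dynamic for dipolar quantum gases below the ground state energy threshold*, J. Funct. Anal. 277 (2019).

[BF2] J. Bellazzini, L. Forcella, *Dynamical collapse of cylindrical symmetric dipolar Bose–Einstein condensates*, Calc. Var. PDE 60 (2021).

[BF3] J. Bellazzini, L. Forcella, *Dynamics of solutions to the Gross–Pitaevskii equation describing dipolar Bose–Einstein condensates*, arXiv:2110.04566.

[CMS] R. Carles, P. Markowich, C. Sparber, *On the Gross–Pitaevskii equation for trapped dipolar quantum gases*, Nonlinearity 21 (2008).

[DFH] V. D. Dinh, L. Forcella, H. Hajaiej, *Mass-energy threshold dynamics for dipolar quantum gases*, arXiv:2009.05933.

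[DM] B. Dodson, J. Murphy, *A new proof of scattering below the ground state for the non-radial focusing NLS*, Math. Res. Lett. 25 (2018).

[DMe] T. Duyckaerts, F. Merle, *Dynamic of threshold solutions for energy-critical NLS*, Geom. Funct. Anal. 18 (2009).

[DR1] T. Duyckaerts, S. Roudenko, *Threshold solutions for the focusing 3d cubic Schrödinger equation*, Rev. Mat. Iberoam. 26 (2010).

[DR2] T. Duyckaerts, S. Roudenko, *Going beyond the threshold: scattering and blow-up in the focusing NLS equation*, Comm. Math. Phys. 334 (2015).

[GI] S. Gustafson, T. Inui, *Blow-up or grow-up for the threshold solutions to the nonlinear Schrödinger equation*, arXiv:2209.04767.

[HK] T. Hmidi, S. Keraani, *Blowup theory for the critical nonlinear Schrödinger equations revisited*, Int. Math. Res. Not. (2005).

[LY] B. Liu, B. Yang, *Finite-time blowup for focusing nonlinear Schrödinger equations with $0<s_c\le1/2$*, arXiv:2612.14554.

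[LZ] Z. Lin, C. Zeng, *Instability, index theorem, and exponential trichotomy for linear Hamiltonian PDEs*, Mem. Amer. Math. Soc. 275 (2022).

[T] T. Tao, *On the asymptotic behavior of large radial data for a focusing non-linear Schrödinger equation*, Dyn. Partial Differ. Equ. 1 (2004).

[Y] B. Yang, *Finite-time blowup for the 3D focusing cubic nonlinear Schrödinger equation*, arXiv:2611.40675.

[Z] T. Zhou, *Threshold solutions for the focusing generalized Hartree equations*, arXiv:2204.01567.
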